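\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\bo}{\boldsymbol{\omega}}
\newcommand{\bb}{\mathbf b}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\Lie}{\mathcal L}
\newcommand{\se}{\mathsf e}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Rotating viscous stars in general relativity]{Turning point principle for rotating viscous stars in general relativity}
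\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear stability of rigidly rotating gaseous stars governed by the Einstein equations with viscosity of Israel--Stewart type. No symmetry is imposed on the perturbations. Without viscosity, such stars are subject to the Chandrasekhar--Friedman--Schutz instability, which is driven by gravitational radiation. For weakly relativistic stars, we show that any viscosity between $Cc^{-5}$ and $1$ removes this instability, where $c$ is the speed of light. More precisely, we prove a relativistic Kelvin--Tait--Chetaev theorem: the number of unstable modes modulo gauge equals the Morse index of the constrained energy of the limiting Newtonian star, provided that this energy is nondegenerate. The rotation need not be slow. When the index is zero, localized perturbations decay. In particular, slowly rotating viscous stars obey the turning point principle.
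\end{abstract}

\maketitle

\section{Introduction}

Consider the Einstein equations for a viscous barotropic gas surrounded by vacuum, with a relaxation law of Israel--Stewart type \cite{IS} for the viscous stress:
\begin{equation}\label{EIS}
\left\{
\begin{aligned}
&G^{ab}=8\pi T^{ab},\qquad T^{ab}=\ep^2q\rho\,u^au^b+\ep^4p\,g^{ab}+\Pi^{ab},\\
&\ep^{-1}\tau\,\Lie_u\Pi_{ab}+\Pi_{ab}=-\ep^3\tau p\,(\cC\Theta)_{ab}.
\end{aligned}\right.
\end{equation}
Here $\ep=1/c$, the coordinate $t$ is $c$ times the Newtonian time, $u$ is the unit four-velocity, $\rho$ is the density and $p=P(\rho)$ is the pressure. The stress $\Pi$ is symmetric and orthogonal to $u$. With $\gamma_{ab}=g_{ab}+u_au_b$, the rate of strain is $\Theta=\frac12\Lie_u\gamma$, and
\[
\cC\Theta=2\nu_1\big(\Theta-\tfrac13(\tr\Theta)\gamma\big)+\nu_2(\tr\Theta)\gamma
\]
for fixed $\nu_1,\nu_2>0$. The equation of state is assumed to satisfy

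\smallskip
\noindent(P) $P\in C^2(0,\infty)$, $P(0^+)=0$ and $P'>0$. For some $\gamma_1\in(\frac65,2)$, as $s\to0^+$, $s^{1-\gamma_1}P'(s)$ has a positive limit and $P''(s)=O(s^{\gamma_1-2})$.
\smallskip

\noindent We regard $\rho$ and $p$ as functions of the enthalpy $w=\int_0^\rho P'(s)s^{-1}ds$, extended by zero to $w\le0$. We write $\rho'=d\rho/dw$ and $q=1+\ep^2w$. In Newtonian units, $\tau$ is the relaxation time, and the shear and bulk viscosities are $\nu_1\tau p$ and $\nu_2\tau p$. This is the scaling of kinetic theory. It keeps the viscous signal speeds comparable to the sound speed up to the vacuum boundary.

The stability of Newtonian stars is fairly well understood. Let $\rho_\mu$ be the non-rotating star with center density $\mu$, and let $M_\mu$ be its mass. Lin and Zeng \cite{LZ} proved the turning point principle for the Euler--Poisson system: the number $n^u_{EP}(\mu)$ of unstable modes can be read from the mass-radius curve. Cheng, Lin and Wang \cite{CLW} showed, by a Kelvin--Tait--Chetaev theorem, that viscosity does not alter the number of unstable radial modes. They also extended the nonlinear results of \cite{JT,LXZ}. Recently they counted the axisymmetric unstable modes of rigidly rotating viscous stars \cite{CLW2}, and proved nonlinear axisymmetric stability of slowly rotating polytropes \cite{CLW3}. Nonaxisymmetric perturbations and a relativistic extension with a causal dissipative model are among the problems left open in \cite{CLW2}. For radial perturbations of static relativistic stars we refer to \cite{HL}, and to \cite{CY} in the viscous case.

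In general relativity, rotation changes the problem. Gravitational waves carry away angular momentum, and so they can \emph{increase} the energy in the rotating frame. This is the instability of Chandrasekhar \cite{Ch} and Friedman and Schutz \cite{FS}. Friedman \cite{F} showed that every rotating perfect fluid star, however slowly it rotates, is unstable or marginally unstable in the sense of canonical energy. It has long been expected that viscosity restores stability. Lindblom and Detweiler \cite{LD} found this for Maclaurin spheroids with a radiation reaction force, and Lindblom and Hiscock \cite{LH} argued for it in general relativity by comparing dissipation rates. We know of no earlier proof that any rotating star is linearly stable to general perturbations for the Einstein equations.

To state the results, we call $(\Omega,w,\omega)$ a \emph{Newtonian star} if the following holds. The set $\Omega\subset\mathbb R^3$ is a bounded connected open set. Both $\Omega$ and $w$ are invariant under rotations about the $x_3$-axis and under $x_3\mapsto-x_3$. With $\bo=\omega e_3$ and a constant $\kappa$,
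\begin{equation}\label{Nstar}
w=\kappa-V_\rho+\tfrac12|\bo\times x|^2,\qquad V_\rho(x)=-\int_\Omega\frac{\rho(w(y))}{|x-y|}dy .
\end{equation}
Finally, $w>0$ in $\Omega$, while $w=0$ and $\nabla w\ne0$ on $\partial\Omega$. Perturbations $U=(\varrho,v,S)$ of the density, velocity and viscous stress belong to the complex Hilbert space $\cH$ with norm
\[
\|U\|^2=\int_\Omega\Big(\frac{|\varrho|^2}{\rho'}+\rho|v|^2+\frac{S:\cC^{-1}\bar S}{p}\Big)dx .
\]
The second variation of the energy in the rotating frame is
\[
E(U)=\|U\|^2+\int_\Omega V_\varrho\,\bar\varrho\,dx .
\]
The variations of the mass, center of mass, momentum and angular momentum are
\[
Q(U)=\Big(\int\varrho,\ \int\varrho x,\ \int j,\ \int x\times j\Big),\qquad j=\rho v+\varrho\,\bo\times x .
\]
Let $\cH_0=\ker Q$. The star is \emph{nondegenerate} if the Hermitian form $E|_{\cH_0}$ has trivial kernel. We denote the Morse index of this form by $n^-$. It is finite, since the gravitational term is compact.

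Fix a nondegenerate star $(\Omega_0,w_0,\omega_0)$ with angular momentum $J_0$. For $(\ep,J)$ near $(0,J_0)$, Lemma \ref{lem:exist} gives an asymptotically flat, rigidly rotating solution of \eqref{EIS} close to it. We call this solution the \emph{relativistic star}. It is independent of $\tau$, and its angular velocity is nonzero if $J\ne0$. The linearization of \eqref{EIS} at this star, in the unknowns $U$ and $h=\ep^{-2}\delta g$, is given in Section \ref{ss:lin}.

A \emph{growing solution} is a finite sum of terms $t^ke^{\lambda t}(U,h)$ that solves the linearized system, where
\[
\Re\lambda>0,\qquad U\in\cH,\qquad \int p|\nabla v|^2<\infty,\qquad h\in H^2(\mathbb R^3).
\]
It is \emph{pure gauge} if it is the Lie derivative of the star along a vector field of the same form with coefficients in $H^3(\mathbb R^3)$. Let $n^u$ be the dimension of the space of growing solutions modulo pure gauge ones. Our main result is the following.

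\begin{theorem}\label{thm:main}
Assume (P), and let $(\Omega_0,w_0,\omega_0)$ be a nondegenerate Newtonian star. There exist $\delta_0,C_0>0$ such that
\[
n^u=n^-
\]
whenever $\ep>0$, $\ep+|J-J_0|\le\delta_0$ and $C_0\ep^5\le\tau\le1$.
\end{theorem}

In the stable case we obtain more than the absence of growing modes. Let $\Lie_\varphi$ be the Lie derivative along $\partial_\varphi=x_1\partial_2-x_2\partial_1$.

\begin{theorem}\label{thm:decay}
In Theorem \ref{thm:main}, suppose that $n^-=0$. Let $(U,h)$ solve the linearized system for $t\ge0$ in the harmonic gauge \eqref{gauge}. Assume that all derivatives $\partial_t^j\Lie_\varphi^k(U,h)$ are continuous in $t$ with values in the spaces above, and that $h(0)$ and $\partial_th(0)$ have compact support. Then for every $R>0$,
\[
\int_0^\infty\Big(\|U(t)\|^2+\|h(t)\|^2_{H^1(|x|<R)}\Big)dt<\infty ,
\]
and the integrand tends to zero as $t\to\infty$.
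\end{theorem}

Taking $\omega_0=0$ gives the turning point principle for slow rotation.

\begin{corollary}\label{cor:tpp}
Assume (P) and $\frac{dM_\mu}{d\mu}\ne0$. Then $\rho_\mu$ is nondegenerate. For small $\ep$ and $|J|$, and $C_0\ep^5\le\tau\le1$, the relativistic stars close to $\rho_\mu$ satisfy
\[
n^u=n^u_{EP}(\mu).
\]
Thus, by \cite[Theorem 1.1]{LZ}, for small $\mu$ this number is $1$ if $\gamma_1<\frac43$ and $0$ if $\gamma_1>\frac43$. As $\mu$ increases, it changes only across extrema of $M_\mu$. It gains $1$ if the mass-radius curve (radius horizontal, mass vertical) turns counterclockwise there, and loses $1$ if the curve turns clockwise.
\end{corollary}

For example, Theorem \ref{thm:decay} applies to slowly rotating, weakly relativistic polytropes with $\frac43<\gamma_1<2$ and white dwarfs.

\begin{remark}
The rate $\ep^5$ is that of quadrupole radiation, the order at which viscosity and radiation compete in \cite{LD}. We do not prove that the exponent is optimal for a given star. The results are linear and concern weak fields. The constants depend on the limiting star, so the relativistic shift of a turning point is not determined.
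\end{remark}

We now describe the proof. Let $\sigma$ be the frequency of a mode in the rotating frame, in Newtonian units. Since $\tau$ may be far smaller than the post-Newtonian corrections, the problem is not a small perturbation of a uniformly damped one. We use an exact energy identity, in which every conservative correction carries a factor $\Re\sigma$. What remains is the viscous dissipation and a flux at the inner edge of the wave zone. For a normalized mode, we bound the dissipation from below by a multiple of $\min(\tau\langle\sigma\rangle^2,1)$, and the flux from above by a multiple of $\min(\ep^5\langle\sigma\rangle^2,\ep^3)$. Both bounds are uniform in the frequency and in the azimuthal number.

The flux bound adapts the classical derivation of the quadrupole formula \cite{LL}: the spatial components of the field have a small source, and the gauge condition determines the others. The dissipation vanishes on rigid motions. We exclude these by conservation laws which follow from the field equations, uniformly as $\lambda\to0$. The resulting estimate prevents modes from entering or leaving the right half plane as $\tau$ increases to $1$. At $\tau=1$ we can compare with the Newtonian problem. Counting modes by a homotopy in the damping goes back to \cite{CLW}, and the use of the Gohberg--Sigal theorem for such counts appears in \cite{CLW2}.

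Section \ref{s2} treats the Newtonian limit. In Section \ref{s3} we construct the relativistic stars and linearize. Section \ref{s4} contains the estimates of the gravitational field. Theorem \ref{thm:main} and Corollary \ref{cor:tpp} are proved in Section \ref{s5}, and Theorem \ref{thm:decay} in Section \ref{s6}.

\medskip
\textbf{Notations.} Constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $P,\nu_1,\nu_2$ and the fixed Newtonian star. The symbol $o(1)$ refers to $(\ep,J)\to(0,J_0)$, uniformly in all other parameters. We always take $\delta_0$ small and $0<\tau\le1$. We write $\|f\|_a^2=\int_\Omega a|f|^2$ for a weight $a$, and $\langle x\rangle=1+|x|$. The Minkowski metric is $\eta$. The indices $a,b,c,d$ run over $0,\dots,3$, and $i,j$ over $1,2,3$. The unit of length is chosen so that $\overline{\Omega}_0\subset B=\{|x|<1\}$.

\section{Kelvin--Tait--Chetaev theorem in the Newtonian limit}\label{s2}

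In this section we drop the subscript $0$ from the fixed star. Let $d=\operatorname{dist}(\cdot,\partial\Omega)$ and $\alpha=1/(\gamma_1-1)>1$. By (P),
\[
w\sim d,\qquad \rho'\sim d^{\alpha-1},\qquad\rho\sim d^\alpha,\qquad p\sim d^{\alpha+1}\quad\text{in }\Omega .
\]
Let $\cV$ be the space of vector fields with $\|v\|_\cV^2=\|\nabla v\|_p^2+\|v\|_p^2<\infty$, and let $\cV^*$ be its antidual.

\begin{lemma}\label{lem:weights}
(i) $\|v\|_{\rho'}+\|\dv(\rho v)\|_{1/\rho'}\lesssim\|v\|_\cV$. Moreover, $C_c^\infty(\Omega)$ is dense in $\cV$, and $\cV\hookrightarrow L^2_\rho$ is compact.

(ii) $\|v\|_\cV\lesssim\|\sym\nabla v\|_p+\|v\|_p$.

(iii) $\inf_{z\in\mathbb C}\|\psi-z\|_{\rho'}\lesssim\|\rho\nabla\psi\|_{\cV^*}$ for $\psi\in L^2_{\rho'}$.
\end{lemma}

\begin{proof}
Hardy's inequality gives $\int d^{\alpha-1}|v|^2\lesssim\|v\|_\cV^2$. The bound in (i) follows because $\rho^2/\rho'\sim p$. The same inequality allows us to cut off near $\partial\Omega$, and it gives $\int_{d<s}\rho|v|^2\lesssim s\|v\|^2_\cV$. This proves the density and, with Rellich's theorem, the compactness.

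For $0<s<s_0$, with $s_0$ small, the domains $\Omega_s=\{w>s\}$ are connected and uniformly Lipschitz. Integrating the square of Korn's second inequality on $\Omega_s$ against $s^\alpha ds$ gives (ii).

For (iii), write $\rho\nabla\psi=p\zeta-\dv(p\nabla\zeta)$ with $\|\zeta\|_\cV=\|\rho\nabla\psi\|_{\cV^*}$. Then
\[
\nabla\psi=-\dv(p\rho^{-1}\nabla\zeta)+O(|\zeta|+|\nabla\zeta|).
\]
Let $z$ be the mean of $\psi$ over a fixed interior ball. Ne\v{c}as' inequality and Hardy's inequality in $H^1_0(\Omega_s)$ yield
\[
\|\psi-z\|_{L^2(\Omega_s)}\lesssim\|\nabla\psi\|_{H^{-1}(\Omega_s)}\lesssim\big\|d(|\zeta|+|\nabla\zeta|)\big\|_{L^2(\Omega_s)} .
\]
We square this and integrate against $s^{\alpha-2}ds$.
\end{proof}

Let $L\varrho=\varrho/\rho'+V_\varrho$. For $\tau=1$, the Newtonian eigenvalue problem in the rotating frame is
\begin{equation}\label{newton}
\left\{
\begin{aligned}
&\sigma\varrho+\dv(\rho v)=0,\\
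&\rho(\sigma v+2\bo\times v+\nabla L\varrho)+\dv S=0,\\
&(\sigma+1)S+p\,\cC\sym\nabla v=0 .
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $U\in\cH_0$ satisfy $S=0$, $\sym\nabla v=0$ and the first two equations of \eqref{newton} for some $\sigma\in\mathbb C$. Then $U=0$.
\end{lemma}

\begin{proof}
We have $v=v_0+\bb\times x$. Since $\int\rho x=0$ and $Q(U)=0$, we get $v_0=0$. Dividing the second equation by $\rho$ and taking the curl gives $\sigma\bb=\bb\times\bo$.

If $\sigma\ne0$, then $\varrho=-\sigma^{-1}(\bb\times x)\cdot\nabla\rho$. Hence $U$ is the variation produced by rotating the star and its angular velocity through the infinitesimal angle $\bb/\sigma$. The angular momentum is $I\bo$, where $I=\int\rho(x_1^2+x_2^2)$, and its variation is $\sigma^{-1}\bb\times I\bo=I\bb$. Thus $\bb=0$ and $U=0$.

If $\sigma=0$, then $\bb\times\bo=0$, and the second equation gives $L\varrho=z+(\bb\times x)\cdot(\bo\times x)$ for a constant $z$. For every $U_1\in\cH_0$,
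\[
E(U,U_1)=z\int\bar\varrho_1+\bb\cdot\int x\times\bar j_1=0 .
\]
Nondegeneracy gives $U=0$.
\end{proof}

Write \eqref{newton} as $\cA U=\sigma U$. The domain of $\cA$ consists of those $U\in\cH$ with $v\in\cV$ and $\cA U\in\cH$.

\begin{theorem}\label{thm:KTC}
The eigenvalues of $\cA$ in $\{\Re\sigma>0\}$ have total algebraic multiplicity $n^-$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:weights}, the operator $v\mapsto(\dv(\rho v),p\,\cC\sym\nabla v)$ with domain $\cV\subset L^2_\rho$ is closed and densely defined. Hence $\cA$ is a bounded perturbation of a skew-adjoint operator, and $s-\cA$ is invertible for large $s>0$. Integration by parts gives
\begin{equation}\label{Ndiss}
\Re E(\cA U,U)=-\int p^{-1}S:\cC^{-1}\bar S .
\end{equation}
For a rigid field $\xi$, \eqref{Nstar} gives $L(\xi\cdot\nabla\rho)=\frac12\xi\cdot\nabla|\bo\times x|^2$. Testing with such fields, we obtain the usual conservation laws
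\[
Q(\cA U)=\Big(0,\ \int j-\bo\times\int\varrho x,\ -\bo\times\int j,\ -\bo\times\int x\times j\Big).
\]
The right side is a matrix with purely imaginary spectrum applied to $Q(U)$. Therefore $(s-\cA)^{-1}$ preserves $\cH_0$, and $\cH_0$ contains the span of the unstable root vectors. Solutions in this span tend to zero as $t\to-\infty$, so $E\le0$ on it by \eqref{Ndiss}. Its dimension is thus at most $n^-$.

For the converse we use the Pontryagin--Krein theorem \cite[\S11]{IKL}: a bounded operator $\mathsf T$ on a Pontryagin space with $n$ negative squares, such that $E(\mathsf TU)\le E(U)$, has an invariant nonpositive subspace of dimension $n$. By \eqref{Ndiss}, it applies to $\mathsf T=(s+\cA)(s-\cA)^{-1}$ on $(\cH_0,E)$. The resulting subspace has dimension $n^-$ and is invariant under $\cA$. Suppose that it contains an eigenvector $U$ with $\Re\sigma\le0$. Then $\Re\sigma\,E(U)\ge0$, and \eqref{Ndiss} gives $S=0$. Hence $\sym\nabla v=0$, contradicting Lemma \ref{lem:rigid}.
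\end{proof}

\section{Rotating relativistic stars and their perturbations}\label{s3}

\subsection{The stationary solutions}

Weakly relativistic rotating stars were first constructed by Heilig \cite{He}; see also \cite{Ma}. We give a short version of this implicit function argument, with the bounds that we need.

Let $\mathfrak g^{ab}=\sqrt{|g|}g^{ab}$ and $\Gamma^a=-|g|^{-1/2}\partial_b\mathfrak g^{ab}$. Subtracting $\nabla^{(a}\Gamma^{b)}-\frac12g^{ab}\nabla_c\Gamma^c$ from $G^{ab}$ gives the reduced Einstein equations
\begin{equation}\label{reduced}
\mathfrak g^{cd}\partial_c\partial_d\mathfrak g^{ab}+\mathcal N^{ab}(\mathfrak g;\partial\mathfrak g,\partial\mathfrak g)=16\pi|g|T^{ab},
\end{equation}
where $\mathcal N$ is quadratic in $\partial\mathfrak g$. If \eqref{reduced} holds and $\nabla_aT^{ab}=0$, then the Bianchi identity gives
\begin{equation}\label{bianchi}
\nabla^a\nabla_a\Gamma_b+R_b{}^c\Gamma_c=0 .
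\end{equation}
Since $dp=\rho\,dw$, the conservation law can be written as
\begin{equation}\label{cons}
\ep^2\big[\nabla_a(\rho u^a)\,qu^\flat+\rho\,i_ud(qu^\flat)\big]+\nabla\cdot\Pi=0 .
\end{equation}

\begin{lemma}\label{lem:exist}
For small $\ep+|J-J_0|$, the system \eqref{EIS} has a stationary axisymmetric solution with $\Gamma=0$, $\Pi=0$ and
\begin{equation}\label{AF}
|\partial^k(g-\eta)|\lesssim\ep^2\langle x\rangle^{-1-k},\qquad k\le3 .
\end{equation}
In the fluid region $\Omega$,
\begin{equation}\label{bern}
u=K/N,\quad K=\partial_t+\ep\omega\partial_\varphi,\quad N=\sqrt{-g(K,K)},\quad qN=1+\ep^2\kappa .
\end{equation}
Moreover, $\int\rho\,dx$ is the mass of the Newtonian star, and $\omega\int\rho(x_1^2+x_2^2)dx=J$. As $(\ep,J)\to(0,J_0)$, we have $\omega\to\omega_0$, and $w\to w_0$ in $C^2$ near $\overline\Omega_0$.
\end{lemma}

\begin{proof}
By (P), $\rho(\cdot)\in C^{1,2\beta}_{loc}(\mathbb R)$ for some small $\beta>0$. Let $C^{l,\beta}_{-j}$ be the weighted H\"older space of functions that are $O(\langle x\rangle^{-j})$ and gain one power of decay with each derivative. The Newtonian potential $\Delta^{-1}$ maps $C^{0,\beta}_{-4}$ boundedly to $C^{2,\beta}_{-1}$. Choose a symmetric neighborhood $\mathcal O\Subset B$ of $\overline\Omega_0$ with $w_0<0$ on $\overline{\mathcal O}\setminus\overline\Omega_0$.

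Put $\mathfrak g=\eta+\ep^2k$, where $k\in C^{2,\beta}_{-1}$ has the symmetries of the star. Define $u$ and $w$ in $\mathcal O$ by \eqref{bern}, and let $T=0$ outside $\mathcal O$. Then $w$ is a smooth function of $(\ep,\kappa,\omega,x,k)$, and
\[
w=\kappa-\tfrac14(k^{00}+k^{jj})+\tfrac12|\bo\times x|^2+O(\ep).
\]
Divide \eqref{reduced} by $\ep^2$, apply $\Delta^{-1}$, and add the two integral conditions. This is a $C^1$ equation for $(k,\kappa,\omega)$. At $(0,J_0)$ it is solved by the Newtonian star, with $k^{00}=4V_\rho$ and all other components zero.

The derivative at this point is a compact perturbation of the identity. For an element of its kernel, $\varrho=\rho'\delta w$ satisfies
\[
L\varrho=\delta\kappa+\omega_0\delta\omega(x_1^2+x_2^2),\qquad\delta k^{00}=4V_\varrho,\qquad\delta k^{ai}=0 .
\]
Thus $(\varrho,\delta\omega\,e_3\times x,0)$ lies in $\cH_0$ and solves \eqref{newton} with $\sigma=0$. It vanishes by Lemma \ref{lem:rigid}, so the implicit function theorem applies. Schauder estimates bound $k$ in $C^{3,\beta}_{-1}$, which gives \eqref{AF}.

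Since $K$ is a Killing field and $qN$ is constant, we have $\Theta=0$, $\nabla_a(\rho u^a)=0$ and $i_Kd(qu^\flat)=0$. Hence \eqref{cons} and \eqref{bianchi} hold. Applying $\Delta^{-1}$ to \eqref{bianchi} gives $\|\Gamma\|_{C^{2,\beta}_{-1}}\lesssim\ep^2\|\Gamma\|_{C^{2,\beta}_{-1}}$. Therefore $\Gamma=0$.
\end{proof}

From now on, the weights and spaces refer to the relativistic star. Flowing along $\nabla w_0$, we obtain diffeomorphisms $\overline\Omega_0\to\overline\Omega$ that commute with the axial rotations, tend to the identity in $C^1$, and pull $w$ back to $w_0$ near $\partial\Omega_0$. We use them, componentwise, to identify the spaces on $\Omega$ and $\Omega_0$. The weights $\rho',\rho,p$ then change by factors $1+o(1)$. Consequently Lemma \ref{lem:weights} holds uniformly, and $E$, $Q$ and $\dv(\rho\,\cdot):\cV\to L^2_{1/\rho'}$ converge in norm to their Newtonian versions.

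\subsection{The linearized system}\label{ss:lin}

Near the star, use coordinates rotating with $K$ that agree with $x$ at $t=0$. Then $g=-N^2(dt+\ep A)^2+\gamma$, where, in $C^1$,
\[
N=1+O(\ep^2),\qquad\gamma_{ij}=\delta_{ij}+O(\ep^2),\qquad A=-(\bo\times x)\cdot dx+O(\ep).
\]
The volume element $d\gamma$ satisfies $N\,d\gamma=\sqrt{|g|}\,dx$. Tensors orthogonal to $u$ are identified with tensors on $(\Omega,\gamma)$, and $\perp$ denotes the projection onto them. Write $\sigma=\ep^{-1}\Lie_K$. The projected covariant derivative is
\[
D=\nabla^\gamma-\ep^2A\sigma .
\]
The real two-form $W=\ep^{-1}d(qu^\flat)=-qN\,dA$ satisfies $i_vW=2\bo\times v+O(\ep|v|)$.

We parametrize perturbations by
\[
\delta g=\ep^2h,\quad\delta w=\chi,\quad\delta u=\frac{\ep v}N+\frac{\ep^2}2h_{uu}u,\quad\delta\Pi=\frac{\ep^4S}N ,
\]
where $v$ and $S$ are orthogonal to $u$, and $h_{uu}=h(u,u)$. Set
\begin{equation}\label{rhopsi}
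\varrho=\rho'\chi+\tfrac12\ep^2\rho\tr h^\perp,\qquad\psi=N\big(\chi-\tfrac12qh_{uu}\big).
\end{equation}
The unknowns are $U=(\varrho,v,S)$ and $h$; the functions $\chi$ and $\psi$ are determined by \eqref{rhopsi}. Direct computation gives
\begin{gather*}
\delta(\sqrt{|g|}\rho u)=\sqrt{|g|}\,(\varrho u+\ep\rho v/N),\qquad i_K\delta(qu^\flat)=-\ep^2\psi,\\
\delta(qu^\flat)^\perp=\ep q\big(v/N+\ep h(u,\cdot)^\perp\big).
\end{gather*}
To first order, $u$ is parallel to $K+\ep v$. Hence $\delta\Theta=(2N)^{-1}(\ep\Lie_vg+\ep^2\Lie_Kh)^\perp$. Also $u\cdot(\nabla\cdot\delta\Pi)=0$, because the star has $\Theta=0$. Using Cartan's formula, we find that the linearizations of \eqref{cons} and of the relaxation law are
\begin{align}
\sigma\varrho+D\cdot(\rho v)&=0,\label{L1}\\
\rho\big[q\sigma\big(v/N+\ep h(u,\cdot)^\perp\big)+D\psi+i_vW\big]+D\cdot S&=0,\label{L2}\\
(1/\tau+\sigma/N)S+p\,\cC\se&=0,\label{L3}
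\end{align}
where
\[
\se=\sym Dv+\tfrac12\ep^2\sigma h^\perp .
\]
No boundary condition is needed. By Lemma \ref{lem:weights}(i), \eqref{L2} holds in $\cV^*$. The linearized conservation law also holds across $\partial\Omega$. To see this, cut off with a function of $w$, and use that $u^a\partial_aw=0$ and that $\rho\chi/d$, $\rho v/d$ and $S/d$ belong to $L^2$.

Define $\mathcal T^{ab}$ by $\delta(\sqrt{|g|}T^{ab})=\ep^2\sqrt{|g|}\,\mathcal T^{ab}$. Then
\begin{align}
\mathcal T^{ab}={}&q\big(\varrho+\tfrac12\ep^2\rho h_{uu}\big)u^au^b+\frac{2\ep q\rho}Nu^{(a}v^{b)}+\ep^2\rho\chi\gamma^{ab}+\frac{\ep^2}NS^{ab}\notag\\
&+\ep^4p\big(\tfrac12(\tr h)g^{ab}-h^{ab}\big).\label{calT}
\end{align}
For the field equations we return to the nonrotating coordinates. Let
\[
H^{ab}=\ep^{-2}\delta\mathfrak g^{ab}=-\sqrt{|g|}\big(h^{ab}-\tfrac12g^{ab}\tr h\big),\qquad\Box=g^{cd}\partial_c\partial_d .
\]
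Linearizing \eqref{reduced} and moving all terms with $h$ to the left, we obtain
\begin{equation}\label{L4}
\Box H+B_1\partial H+B_0H=f,\qquad|B_1|\lesssim\ep^2\langle x\rangle^{-2},\quad|B_0|\lesssim\ep^2\langle x\rangle^{-3}.
\end{equation}
Here $f$ is $16\pi\sqrt{|g|}\,\mathcal T$ evaluated at $(U,0)$. It is supported in $\overline\Omega$. Up to errors $O(\ep^2\|U\|)$ in $L^2$,
\begin{equation}\label{source}
f^{00}=16\pi\varrho,\qquad f^{0i}=16\pi\ep\,j^i,\qquad f^{ij}=0 .
\end{equation}
The harmonic gauge condition is
\begin{equation}\label{gauge}
\partial_bH^{ab}=0 .
\end{equation}
Under this condition, \eqref{L4} is equivalent to the linearized Einstein equations.

A \emph{mode} is a solution on which $\partial_t=\lambda$ and $\Lie_\varphi=im$, with $m\in\mathbb Z$. For a mode, $\sigma$ is the number
\[
\sigma=\lambda/\ep+im\omega .
\]
We assume throughout that $\Re\lambda>0$.

\section{Estimates of the gravitational field}\label{s4}

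\subsection{A uniform resolvent estimate}

In this section $\partial_t$ is replaced by $\lambda$, and $R$ ranges over $1,2,4,\dots$. Let $[F]_R$ be $R^{-3/2}$ times the $L^2$ norm of $F$ on $\{R\le|x|<2R\}$, or on $\{|x|<2\}$ if $R=1$. Define
\begin{gather*}
\ell_R=\min(R,|\lambda|^{-1}),\qquad|H|_R=[H]_R+\ell_R[\nabla H]_R+\ell_R^2[\nabla^2H]_R,\\
\|H\|_X=\sup_RR|H|_R,\qquad\|F\|_Y=\sum_RR^2\ell_R[F]_R .
\end{gather*}
The wave zone begins at the radius $\Lambda=\max(1,|\lambda|^{-1})$. Fix $\theta_0\in C_c^\infty(|x|<4)$ with $0\le\theta_0\le1$ and $\theta_0=1$ on $|x|\le2$. Put $\theta(x)=\theta_0(x/\Lambda)$. The form of the Newtonian kernel and interior elliptic estimates give
\begin{equation}\label{pot}
|\Delta^{-1}F|_R\lesssim\sum_{R'}\frac{R'^3[F]_{R'}}{\max(R,R')} .
\end{equation}

We use the local energy estimate of Metcalfe and Tataru \cite{MT}, in the form recalled in \cite[Section 1]{MST}. If $|\partial^k(g-\eta)|\le\delta\langle x\rangle^{-1-k}$ for $k\le2$, with $\delta$ small, then on any time interval $[t_0,t_1]$,
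\begin{equation}\label{LED}
\sup_RR\big\|[\partial\phi]_R\big\|_{L^2_t}\lesssim\|\partial\phi(t_0)\|_{L^2}+\sum_RR^2\big\|[\Box\phi]_R\big\|_{L^2_t}.
\end{equation}

\begin{lemma}\label{lem:res}
For $H\in H^2(\mathbb R^3)$, we have $\|H\|_X\lesssim\|\Box H\|_Y$. If $|\lambda|<1$, then also
\begin{equation}\label{near}
\big|H-\Delta^{-1}\big(\theta(\Delta-\lambda^2)H\big)\big|_R\lesssim\Lambda^{-1}\|\Box H\|_Y\qquad\text{for }R\lesssim\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Case 1}: $|\lambda|\ge1$. Apply \eqref{LED} to $e^{\lambda t}H$ with $t_1=0$ and $t_0\to-\infty$. This gives
\[
\sup_RR\big(|\lambda|[H]_R+[\nabla H]_R\big)\lesssim|\lambda|\,\|\Box H\|_Y .
\]
The second derivatives are bounded by interior estimates for $g^{ij}\partial_i\partial_j$.

\textbf{Case 2}: $|\lambda|<1$. Write $\Box=\Delta-\lambda^2+\mathcal R$. By \eqref{AF},
\begin{equation}\label{Rem}
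[\mathcal RH]_R\lesssim\ep^2R^{-1}\ell_R^{-2}|H|_R .
\end{equation}
Let $M=\|\Box H\|_Y+\ep^2\|H\|_X$. The function $F_1=\theta(\Delta-\lambda^2)H$ satisfies $\|F_1\|_Y\lesssim M$. By \eqref{pot}, $H_1=\Delta^{-1}F_1$ satisfies $\|H_1\|_X\lesssim M$. Put $\tilde\theta(x)=\theta(x/2)$ and $H_2=H-\tilde\theta H_1$. Then
\[
\big(\Delta-\lambda^2+(1-\theta)\mathcal R\big)H_2=(1-\theta)\Box H-[\Delta,\tilde\theta]H_1+\lambda^2\tilde\theta H_1-(1-\theta)\mathcal R(\tilde\theta H_1).
\]
The last three terms are supported in $|x|\le8\Lambda$ and have $L^2$ norm $O(M\Lambda^{-3/2})$.

The function $\hat H(y)=\Lambda H_2(\Lambda y)$ thus solves a wave equation at a frequency of modulus one. Its source is $O(M)$ in the corresponding $Y$ norm, and its metric satisfies the hypothesis of \eqref{LED} with $\delta\lesssim\ep^2/\Lambda$. By Case 1, $\hat H$ is $O(M)$ in the corresponding $X$ norm. Scaling back gives $R|H_2|_R\lesssim M$ for $R\gtrsim\Lambda$. For $R\lesssim\Lambda$, we use the local embedding $H^2\subset L^\infty\cap W^{1,6}$ for $\hat H$ and H\"older's inequality to get
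\[
|H_2|_R\lesssim M\big(\Lambda^{-1}+R^{1/2}\Lambda^{-3/2}\big)\lesssim M\Lambda^{-1}.
\]
Hence $\|H\|_X\lesssim M$. This norm is finite, so the term $\ep^2\|H\|_X$ can be absorbed. The last display also proves \eqref{near}, since $1-\tilde\theta$ is supported in $|x|\ge4\Lambda$.
\end{proof}

The lower order terms in \eqref{L4} satisfy
\begin{equation}\label{lot}
[B_1\partial H+B_0H]_R\lesssim\ep^2R^{-2}\ell_R^{-1}|H|_R,\qquad\|B_1\partial H+B_0H\|_Y\lesssim\ep^2\|H\|_X .
\end{equation}
So every operator of the form in \eqref{L4} is injective on $H^2$. Since $\Gamma=0$, we have $\sqrt{|g|}\,\Box=\partial_a\mathfrak g^{ab}\partial_b$, and
\[
-\Re\int\bar\lambda\bar H\sqrt{|g|}\,\Box H\sim\Re\lambda\int\big(|\nabla H|^2+|\lambda H|^2\big).
\]
By the Lax--Milgram theorem and elliptic regularity, $\Box:H^{k+2}\to H^k$ is an isomorphism for $k=0,1$. The lower order terms are compact from $H^2$ to $L^2$. Therefore every operator of the form in \eqref{L4} is an isomorphism from $H^2$ to $L^2$.

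\begin{lemma}\label{lem:gauge}
Every growing solution of \eqref{L1}--\eqref{L3} and \eqref{L4} satisfies \eqref{gauge}. The space of these solutions has dimension $n^u$.
\end{lemma}

\begin{proof}
By the linearization of \eqref{bianchi}, $\partial_bH^{ab}$ solves a homogeneous system of the form \eqref{L4}. For each exponent $\lambda$, the coefficient of the highest power of $t$ is in $H^2$ by elliptic regularity, and so it vanishes. This proves \eqref{gauge}.

A gauge field $\zeta$ changes $\partial_bH^{ab}$ by $-\ep^{-2}\sqrt{|g|}\,\Box\zeta^a$. Since $\Box:H^3\to H^1$ is invertible, each gauge class of growing solutions has exactly one representative satisfying \eqref{gauge}.
\end{proof}

\subsection{The near zone and the conservation laws}

For Theorem \ref{thm:decay} we must allow small errors in the equations. Add $r_1$, $\rho r_2$, $r_3$, $r_4$ and $r_5$ to the right sides of \eqref{L1}, \eqref{L2}, \eqref{L3}, \eqref{L4} and \eqref{gauge}, respectively. Let
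\[
\|r\|_*=\|(r_1,r_2,r_3)\|+\|\langle x\rangle^6r_4\|_{L^2}+\|\langle x\rangle^6r_5\|_{H^1}.
\]
An \emph{approximate mode} is a mode of this forced system, with $v\in\cV$ and $h\in H^2$, such that
\begin{equation}\label{approx}
\|U\|=1,\qquad\|r\|_*\le\ep^5(1+|\sigma|+|m|)^{-2}.
\end{equation}
In the rest of this section, $(U,h)$ is an approximate mode. Put
\[
h_1=|\nabla h|+|\lambda||h|+\langle x\rangle^{-1}|h| .
\]
From $\Lie_\varphi h=imh$ and $\ep\sigma=\lambda+i\ep m\omega$, we have the pointwise bounds
\begin{equation}\label{angular}
\langle m\rangle|h|\lesssim\langle x\rangle h_1,\qquad\ep|\sigma||h|\lesssim|\lambda||h|+\ep\langle x\rangle h_1 .
\end{equation}

\begin{lemma}\label{lem:size}
We have
\begin{gather}
\|H\|_X\lesssim\ell_1,\qquad\|H^{0i}\|_X\lesssim\ep\ell_1,\qquad\|H^{ij}\|_X\lesssim\ep^2\ell_1,\label{size}\\
[h_1]_R\lesssim R^{-2},\qquad|\lambda|[h]_R\lesssim\ep R^{-2}\qquad\text{for }R\lesssim\Lambda,\label{size2}\\
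\|h\|_{H^1(B)}+(|\sigma|+|m|)\|h\|_{L^2(B)}\lesssim1,\label{size3}\\
\|h_{uu}+2V_\varrho\|_{L^2(\Omega)}\lesssim\ep+|\lambda|\qquad\text{if }|\lambda|<1.\label{Nlimit}
\end{gather}
Among the equations, only \eqref{L4} is used for \eqref{size} and \eqref{Nlimit}.
\end{lemma}

\begin{proof}
Note that $\|r_4\|_Y\lesssim\ep^5\ell_1$. Applying Lemma \ref{lem:res} to each component, with \eqref{source} and \eqref{lot}, gives \eqref{size}. For $R\lesssim\Lambda$, we have $\ell_R\sim R\ell_1$ and $|\lambda|\le\ell_R^{-1}$. This gives \eqref{size2}, except for the bound on $\lambda H^{00}$. That bound follows from $\lambda H^{00}=r_5^0-\partial_jH^{0j}$. Then \eqref{angular} gives \eqref{size3}.

Write $(\Delta-\lambda^2)H=f+\tilde f$. By \eqref{Rem} and \eqref{lot}, which hold for all $\lambda$,
\begin{equation}\label{ftilde}
[\tilde f]_R\lesssim\ep^2R^{-1}\ell_R^{-2}|H|_R+\ep^5R^{-7}.
\end{equation}
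If $|\lambda|<1$, then \eqref{near} and \eqref{pot} give $H=\Delta^{-1}f+O(\ep^2+|\lambda|)$ in $L^2(B)$. Since $h_{uu}=-\frac12(H^{00}+H^{jj})+O(\ep|H|)$, \eqref{Nlimit} follows from \eqref{source}.
\end{proof}

\begin{lemma}\label{lem:charge}
If $|\lambda|<1$, then $|Q(U)|\lesssim\ep$, and $|H|_R\lesssim R^{-3/2}+\Lambda^{-1}$ for $R\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Let $F=\theta(\Delta-\lambda^2)H=f+\theta\tilde f$. By \eqref{size} and \eqref{ftilde}, $[\tilde f]_R\lesssim\ep^2R^{-4}$ for $R\lesssim\Lambda$. The gauge condition gives
\[
\lambda F^{0a}+\partial_jF^{ja}=\Xi^a:=\tilde f^{ja}\partial_j\theta+\theta(\Delta-\lambda^2)r_5^a .
\]
Integrating by parts in the last term, we find
\[
\Big|\int\Xi\Big|\lesssim\ep^2\Lambda^{-2},\qquad\Big|\int x^i\Xi\Big|\lesssim\ep^2\Lambda^{-1}.
\]
Since $|\lambda|=\Lambda^{-1}$, it follows that
\[
\int F^{0a}=O(\ep^2\Lambda^{-1}),\qquad\lambda\int x^iF^{0a}=\int F^{ia}+O(\ep^2\Lambda^{-1}).
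\]
By the symmetry of $F$, we deduce that
\begin{equation}\label{moments}
\int F^{0a},\quad\int x^iF^{00},\quad\int(x^iF^{0j}-x^jF^{0i})\quad\text{are }O(\ep^2).
\end{equation}
Moreover, $[F]_R\lesssim R^{-4}$ gives $\int|x||F|\lesssim\log(2\Lambda)$. The same identities then show that $|\int F^{ab}|\lesssim\Lambda^{-1/2}$ for all $a,b$.

Subtracting the monopole term from the Newtonian kernel, we now get
\[
|\Delta^{-1}F|_R\lesssim\Lambda^{-1/2}R^{-1}+R^{-2}\log(2R)\lesssim R^{-3/2}\qquad\text{for }R\lesssim\Lambda .
\]
Together with \eqref{near}, this is the claimed bound on $|H|_R$. Inserting it in \eqref{ftilde} removes the logarithm:
\[
\int\langle x\rangle\theta|\tilde f|\lesssim\ep^5+\ep^2\sum_{R\lesssim\Lambda}R\big(R^{-3/2}+\Lambda^{-1}\big)\lesssim\ep^2 .
\]
Thus \eqref{moments} holds with $f$ in place of $F$. By \eqref{source}, $|Q(U)|\lesssim\ep$.
\end{proof}

\subsection{The radiated energy}

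\begin{lemma}\label{lem:rad}
We have
\[
|\sigma|\,\Big|\Im\int_\Omega N\,\mathcal T^{ab}\bar h_{ab}\,d\gamma\Big|\lesssim\ep\Re\sigma+\min\big(\ep^5\langle\sigma\rangle^2,\ep^3\big).
\]
\end{lemma}

\begin{proof}
\textbf{(Step 1)}. Let $\mathcal G^{ab}[h]$ be the derivative of $\sqrt{|g|}G^{ab}$ in the direction $h$. Up to sign, it is the Hessian of the Hilbert action, which has a first order Lagrangian that is quadratic in $\partial g$. Green's identity therefore reads
\[
\Im\big(\mathcal G^{ab}[h]\bar h_{ab}\big)=\partial_a\mathcal J^a,\qquad|\mathcal J|\lesssim|h|\big(|\partial h|+|\partial g||h|\big)\lesssim|h|h_1 .
\]
Here $\mathcal J$ is a Hermitian quadratic expression with stationary coefficients, so $\partial_t\mathcal J=2\Re\lambda\,\mathcal J$.

The field equations give $\mathcal G[h]=8\pi\sqrt{|g|}\,\mathcal T+O(|r_4|+|\nabla r_5|+\langle\lambda\rangle|r_5|)$. Multiply Green's identity by $\theta$ and integrate. Using \eqref{approx} and $\Re\lambda=\ep\Re\sigma$, we bound the quantity in the lemma by a multiple of
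\[
\Re\sigma\,I_1+I_2+\ep^5,\qquad I_1=\int\theta\,\ep|\sigma||h|h_1,\qquad I_2=\frac{|\sigma|}\Lambda\int_\Sigma|h|h_1 ,
\]
where $\Sigma=\{2\Lambda\le|x|\le4\Lambda\}$.

\textbf{(Step 2)}. For $R\lesssim\Lambda$ we have $[h_1]_R\lesssim R^{-1}(R^{-3/2}+\Lambda^{-1})$. This follows from Lemma \ref{lem:charge} if $|\lambda|<1$, and from \eqref{size2} otherwise. By \eqref{angular} and \eqref{size2},
\[
I_1\lesssim\sum_{R\lesssim\Lambda}R^3\big(|\lambda|[h]_R[h_1]_R+\ep R[h_1]_R^2\big)\lesssim\ep\sum_{R\lesssim\Lambda}\big(R^{-1}+R^2\Lambda^{-2}\big)\lesssim\ep .
\]

\textbf{(Step 3)}. Consider the shell $\{\Lambda\le|x|\le8\Lambda\}$, on which $f=0$ and $\ell_R\sim|\lambda|^{-1}$. We measure functions there by $\Lambda^{-3/2}\|\cdot\|_{L^2}$. Put
\[
\delta_*=\ep^2\ell_1\Lambda^{-1}=\ep^2|\lambda|^{-1}\Lambda^{-2}.
\]
By \eqref{size}, $|\lambda|^{-k}\nabla^kH^{ij}=O(\delta_*)$ for $k\le2$. The gauge condition gives
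\[
H^{0i}=\lambda^{-1}(r_5^i-\partial_jH^{ij}),\qquad H^{00}=\lambda^{-1}r_5^0-\lambda^{-2}(\partial_ir_5^i-\partial_i\partial_jH^{ij}).
\]
So all components of $H$ are $O(\delta_*)$. By \eqref{ftilde}, $\lambda^{-2}\Delta H=H+\lambda^{-2}\tilde f$ is also $O(\delta_*)$. Since $|\lambda|^{-1}\le\Lambda$, the interior estimate gives $\nabla H=O(|\lambda|\delta_*)$ on $\Sigma$. Hence
\[
\int_\Sigma h_1^2\lesssim\Lambda^3|\lambda|^2\delta_*^2=\ep^4\Lambda^{-1}=\ep^4\min(1,|\lambda|).
\]
On $\Sigma$, \eqref{angular} gives $|\sigma||h|/\Lambda\lesssim\min(|\sigma|/\langle m\rangle,\ep^{-1})h_1$. Finally, $|\lambda|\lesssim\ep\langle\sigma\rangle\langle m\rangle$. Therefore
\[
I_2\lesssim\ep^4\min(1,|\lambda|)\min\Big(\frac{|\sigma|}{\langle m\rangle},\frac1\ep\Big)\lesssim\min\big(\ep^5\langle\sigma\rangle^2,\ep^3\big).\qedhere
\]
\end{proof}

\section{The turning point principle for rotating relativistic stars}\label{s5}

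\subsection{The viscous dissipation}

For an approximate mode, let
\[
\mathcal D=\frac1\tau\int_\Omega p^{-1}S:\cC^{-1}\bar S\,d\gamma .
\]

\begin{lemma}\label{lem:diss}
Every approximate mode satisfies $\|\se\|_p\gtrsim\langle\sigma\rangle$ and $\mathcal D\gtrsim\min(\tau\langle\sigma\rangle^2,1)$.
\end{lemma}

\begin{proof}
\textbf{(Step 1)}. By \eqref{size3}, we have $\|\psi\|_{\rho'}\lesssim1$ and
\[
\|\se-\sym\nabla v\|_p\lesssim\ep^2\big(\|v\|_\cV+\langle\sigma\rangle\big).
\]
Lemma \ref{lem:weights}(ii) gives $\|v\|_\cV\lesssim M:=\|\se\|_p+1+\ep^2|\sigma|$. Since $\Re\sigma>0$, we have $|1/\tau+\sigma/N|\sim1/\tau+|\sigma|$. Thus \eqref{L1} and \eqref{L3} give
\[
|\sigma|\big(\|\varrho\|_{1/\rho'}+\|S\|_{1/p}\big)\lesssim M .
\]
Testing \eqref{L2} with $\bar v$ gives $|\sigma|\|v\|_\rho^2\lesssim M$. As $\|U\|=1$, we obtain $|\sigma|\lesssim M$. Hence
\begin{equation}\label{step1}
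|\sigma|+\|v\|_\cV\lesssim\|\se\|_p+1 .
\end{equation}

\textbf{(Step 2)}. We claim that $\|\se\|_p\gtrsim1$. Otherwise, there is a sequence of approximate modes with $(\ep,J)\to(0,J_0)$ and $\|\se\|_p\to0$. By \eqref{L3} and $\tau\le1$, we have $\|S\|_{1/p}\to0$. By \eqref{step1} and \eqref{size3}, we may pass to a subsequence along which $\sigma$ converges, $v$ converges weakly in $\cV$ and strongly in $L^2_\rho$, and $h$ converges in $L^2(B)$.

All terms of \eqref{L2} other than $\rho\nabla\psi$ then converge in $\cV^*$. By Lemma \ref{lem:weights}(iii), $\psi$ converges in $L^2_{\rho'}$ along a further subsequence. By \eqref{rhopsi}, $\varrho$ converges in $L^2_{1/\rho'}$. Thus $U$ converges strongly to some $U_\infty$ of norm one.

Different azimuthal numbers are orthogonal, so $m$ stays bounded. Hence $\lambda\to0$. Now \eqref{Nlimit} gives $\psi\to L\varrho_\infty$, and Lemma \ref{lem:charge} gives $Q(U_\infty)=0$. So $U_\infty$ satisfies the hypotheses of Lemma \ref{lem:rigid}, which is a contradiction.

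Together with \eqref{step1}, the claim gives $\|\se\|_p\gtrsim\langle\sigma\rangle$. By \eqref{L3},
\[
\mathcal D\gtrsim\frac{\tau\langle\sigma\rangle^2}{(1+\tau|\sigma|)^2}\gtrsim\min\big(\tau\langle\sigma\rangle^2,1\big).\qedhere
\]
\end{proof}

\subsection{The energy balance}

\begin{theorem}\label{thm:apriori}
There exist $C_0,C_1,c_1>0$ such that, for $C_0\ep^5\le\tau\le1$, every approximate mode satisfies
\[
\Re\sigma\ge c_1\tau,\qquad|\sigma|+|m|\le C_1 .
\]
If $n^-=0$, there is no approximate mode.
\end{theorem}

\begin{proof}
All integrals below are taken with $d\gamma$. We test \eqref{L2} with $\bar v$ and take the real part. The term $W(v,\bar v)$ is purely imaginary. Since $D=\nabla^\gamma-\ep^2\sigma A$,
\begin{align*}
\int\rho\bar v\cdot D\psi&=-\int\psi\,\overline{D\cdot(\rho v)}-2\ep^2\Re\sigma\int\rho\psi A\cdot\bar v,\\
\int\bar v\cdot(D\cdot S)&=-\int S:\bar\se+\tfrac12\ep^2\bar\sigma\int S:\bar h-2\ep^2\Re\sigma\int S(A,\bar v).
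\end{align*}
Substituting \eqref{L1} and \eqref{L3}, we obtain
\begin{equation}\label{balance0}
\Re(\sigma Z)+\Re\sigma\Big[\int\frac{q\rho|v|^2}N+\int\frac{S:\cC^{-1}\bar S}{Np}+O(\ep^2)\Big]+\mathcal D=O(\ep^5),
\end{equation}
where the right side comes only from $r$, and
\[
Z=\int\Big(\varrho\bar\psi+\ep q\rho\,h(u,\bar v)+\tfrac12\ep^2\bar S:h\Big).
\]
By \eqref{rhopsi},
\[
\Im(\varrho\bar\psi)=-\tfrac12N\Im\big(q\varrho\bar h_{uu}+\ep^2\rho\chi\tr\bar h^\perp\big).
\]
The terms of \eqref{calT} that contain $h$ explicitly become real when contracted with $\bar h$. Therefore we have the exact identity
\[
\Im Z=-\tfrac12\Im\int N\,\mathcal T^{ab}\bar h_{ab}.
\]
We write $\Re(\sigma Z)=\Re\sigma\Re Z-\Im\sigma\Im Z$ in \eqref{balance0} and apply Lemma \ref{lem:rad}. This gives
\[
\Re\sigma\,(\mathcal E-C\ep)+\mathcal D\le C\min\big(\ep^5\langle\sigma\rangle^2,\ep^3\big),\qquad\mathcal E=1-\tfrac12\Re\int\varrho\bar h_{uu}.
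\]
If $C_0$ is large and $\ep$ is small, Lemma \ref{lem:diss} shows that the right side is at most $\mathcal D/2$. Hence
\[
\Re\sigma\,(C\ep-\mathcal E)\ge\mathcal D/2\gtrsim\tau .
\]
By \eqref{size3}, $|\mathcal E-1|\lesssim(1+|\sigma|+|m|)^{-1}$. It follows that $\Re\sigma\gtrsim\tau$, that $\mathcal E\le C\ep$, and that $|\sigma|+|m|\lesssim1$.

In particular, $|\lambda|\lesssim\ep$. So $\mathcal E=E(U)+o(1)$ by \eqref{Nlimit}, and $Q(U)=o(1)$ by Lemma \ref{lem:charge}. If $n^-=0$, then $E$ is positive on $\cH_0$. It is coercive there, being a compact perturbation of the squared norm. Thus $\mathcal E\gtrsim1$, which contradicts $\mathcal E\le C\ep$.
\end{proof}

\subsection{Counting the unstable modes}

We use the theorem of Gohberg and Sigal \cite{GS}. Let $\cF(\sigma)$ be a holomorphic family of Fredholm operators that is invertible on a simple closed contour. Its multiplicity at $\sigma_0$ is the dimension of the space of principal parts $v(\sigma)$ at $\sigma_0$ for which $\cF(\sigma)v(\sigma)$ is holomorphic. The total multiplicity inside the contour is finite. It is unchanged by holomorphic perturbations that are sufficiently small on the contour.

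\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{(Step 1)}. Let $\cV_m$ be the subspace of $\cV$ on which $\Lie_\varphi=im$. Given $v\in\cV_m$ and $\Re\sigma>0$, solve \eqref{L1} for $\varrho$ and \eqref{L3} for $S$. The dependence of $S$ on $h$ adds a coefficient of size $O(\ep^4)$ to $B_0$, because $\sigma(1/\tau+\sigma/N)^{-1}$ is bounded. So \eqref{L4} determines $h\in H^2$ uniquely. Let $\cF_m(\sigma;\tau)v\in\cV_m^*$ be the left side of \eqref{L2}. This operator is holomorphic in $\sigma$ and continuous in $\tau$.

The embeddings $\cV\subset L^2_\rho$ and $H^2(B)\subset L^2(B)$ are compact. Hence, up to a compact operator, $\cF_m$ is given by the form
\[
\int\Big(\frac{N}{\sigma\rho'}\dv_\gamma(\rho v)\dv_\gamma(\rho\bar\xi)+\frac{p}{1/\tau+\sigma/N}\,\cC\sym\nabla^\gamma v:\sym\nabla^\gamma\bar\xi+\rho v\cdot\bar\xi\Big)d\gamma .
\]
The real part of this form is coercive by Lemma \ref{lem:weights}(ii). So $\cF_m$ is Fredholm of index zero. By Lemma \ref{lem:gauge}, a nonzero element of its kernel gives, after normalization, an approximate mode with $r=0$. By Theorem \ref{thm:apriori}, $\cF_m(\sigma;\tau)$ is therefore invertible unless $\Re\sigma\ge c_1\tau$ and $|\sigma|+|m|\le C_1$.

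The elimination of $\varrho,S,h$ is holomorphic in $\sigma$. Multiplying by $e^{\lambda t}$ and taking residues thus identifies the principal parts above with the growing solutions of azimuthal number $m$. By Fourier decomposition and Lemma \ref{lem:gauge}, $n^u$ is the sum over $m$ of the total multiplicities of $\cF_m$ in $\{\Re\sigma>0\}$.

\textbf{(Step 2)}. Fix $(\ep,J)$. As $\tau$ ranges over $[C_0\ep^5,1]$, all points where $\cF_m$ is not invertible stay in a fixed compact subset of $\{\Re\sigma>0\}$, and they occur only for $|m|\le C_1$. By the Gohberg--Sigal theorem, $n^u$ is independent of $\tau$ in this interval.

\textbf{(Step 3)}. Let $\tau=1$. Let $\cF_m^0$ be obtained from \eqref{newton} by the same elimination. By Theorem \ref{thm:KTC}, the total multiplicities of the $\cF_m^0$ in $\{\Re\sigma>0\}$ add up to $n^-$. We can choose a contour in this half plane and a finite set of $m$, both independent of $(\ep,J)$, that account for all the multiplicities of $\cF_m^0$ and $\cF_m(\cdot\,;1)$.

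On this contour, $|\lambda|\lesssim\ep$ and $\|U\|+\|h\|_{L^2(B)}\lesssim\|v\|_\cV$. By \eqref{Nlimit}, $\|\psi-L\varrho\|_{\rho'}\lesssim\ep\|v\|_\cV$. Comparing \eqref{L1}--\eqref{L3} with \eqref{newton}, we see that $\cF_m(\sigma;1)=\cF_m^0(\sigma)+o(1)$ in operator norm, uniformly on the contour. The Gohberg--Sigal theorem gives $n^u=n^-$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tpp}]
When $\omega_0=0$, the constraints on $\varrho$ and $v$ decouple. It suffices to study the form $\int\bar\varrho L\varrho$ under the conditions $\int\varrho=0$ and $\int\varrho x=0$. Radial and non-radial densities are orthogonal for this form.

On non-radial densities, the form is nonnegative and its kernel is spanned by the $\partial_i\rho_\mu$. This is the Antonov--Lebovitz theorem \cite[Section 3.4]{LZ}. Since $\int x_j\partial_i\rho_\mu=-M_\mu\delta_{ij}$, the constraint removes this kernel.

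On radial densities of mass zero, the Morse index is $n^u_{EP}(\mu)$ by \cite[Section 3.5]{LZ}. An element of the kernel satisfies $L\varrho=\text{const}$. Then $\chi=\varrho/\rho'$ is a regular radial solution of $\Delta\chi+4\pi\rho'\chi=0$, so $\varrho$ is a multiple of $\partial_\mu\rho_\mu$. Since $\frac{dM_\mu}{d\mu}\ne0$, we get $\varrho=0$. Thus the star is nondegenerate, $n^-=n^u_{EP}(\mu)$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Decay of localized perturbations}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
In this proof, constants may also depend on $\ep$ and $R$. We may assume that the solution is real.

We first show that it grows at most exponentially. Test \eqref{L2} with $v$, now with $\sigma=\ep^{-1}\Lie_K$, and use \eqref{L1} and \eqref{L3}. The terms that contain $A$ combine into time derivatives. In the coupling of $\sigma\varrho$ with $h$, we move the derivative onto $h$. This gives
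\[
\frac d{dt}\Big((1+O(\ep^2))\|U\|^2+O\big(\|U\|\|h\|_{L^2(B)}\big)\Big)\le C\big(\|U\|^2+\|H\|_{H^1}^2+\|\partial_tH\|^2_{L^2}\big).
\]
Add a large multiple of the standard energy inequality for \eqref{L4}, including $\|H\|_{L^2}^2$ in the energy. Gronwall's inequality gives an exponential bound. The same rate works for all derivatives $\partial_t^j\Lie_\varphi^k(U,h)$. By \eqref{L3}, Lemma \ref{lem:weights}(ii) and \eqref{L4}, it also works for $\|v\|_\cV$ and $\|h\|_{H^2}$.

Let $\vartheta(t)$ be smooth, with $\vartheta=0$ for $t\le\frac12$ and $\vartheta=1$ for $t\ge1$. Then $\vartheta\cdot(U,h)$ solves the forced system, with an error $r(t)$ supported in $\frac12\le t\le1$. By finite speed of propagation for \eqref{L4}, $r$ has compact support in $x$. It is smooth in $t$ and $\varphi$ with respect to the norm $\|\cdot\|_*$.

Take the Laplace transform in $t$ and the $m$-th Fourier component in $\varphi$. The transform $\hat r_m(\lambda)$ is entire. Uniformly in $\Re\lambda\ge0$, $\|\hat r_m(\lambda)\|_*$ decays faster than every power of $|\lambda|+|m|$. For large $\Re\lambda$, the transform $(\hat U_m,\hat h_m)$ solves the forced system with error $\hat r_m$.

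Since $n^-=0$, $\cF_m$ is invertible for all $\Re\lambda>0$. Hence $(\hat U_m,\hat h_m)$ extends holomorphically to this half plane as a solution of the forced equations \eqref{L1}--\eqref{L3} and \eqref{L4}. The forced gauge condition persists by the identity theorem. By Theorem \ref{thm:apriori}, no multiple of $(\hat U_m,\hat h_m)$ satisfies \eqref{approx}. Together with Lemma \ref{lem:res} and \eqref{lot}, this gives
\[
\|\hat U_m(\lambda)\|+\|\hat h_m(\lambda)\|_{H^1(|x|<R)}\le C(1+|\lambda|+|m|)^2\|\hat r_m(\lambda)\|_*,\qquad\Re\lambda>0 .
\]
We apply the Paley--Wiener theorem and sum over $m$. It follows that $\vartheta\cdot(U,h)$ and its time derivative belong to $L^2\big(0,\infty;\cH\times H^1(|x|<R)\big)$. Both assertions follow.
\end{proof}

\end{document}
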